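\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathbf g}
\newcommand{\one}{\mathbf 1_-}
\newcommand{\kk}{\langle k\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Rigorous derivation of Sivashinsky's equation]{Rigorous derivation of Sivashinsky's equation from the flame-sheet problem with thermal expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary problem of near-equidiffusional flames, coupled to the zero Mach number Navier--Stokes equations, in a channel in two or three dimensions. No time derivative and no nonlinear term is dropped. Near the cellular threshold and for weak thermal expansion, we prove that the front obeys the equation obtained formally by Sivashinsky in 1977: the Kuramoto--Sivashinsky equation with the nonlocal Darrieus--Landau term. Temperature and velocity need not be prepared. In two dimensions the flame exists and obeys this equation, up to a small residual, for all times, even if the rescaled width grows like a negative power of the small parameter. Its long-time dynamics is governed exactly by a finite system of ordinary differential equations for the front.
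\end{abstract}
\maketitle

\section{Introduction}
A premixed flame couples a free boundary to two diffusing fields and to a viscous gas of variable density. In 1977 Sivashinsky \cite{S77} argued, by formal asymptotics, that near the onset of cellular instability and for weak thermal expansion all of this collapses to one equation for the position of the front:
\begin{equation}\label{S}
\Phi_\tau+4\Delta^2\Phi+a\Delta\Phi+\frac12|\nabla\Phi|^2=\frac b2\Lambda\Phi,\qquad \Lambda=(-\Delta)^{1/2}.
\end{equation}
The term $a\Delta\Phi$ accounts for the diffusive-thermal instability, and $\Lambda\Phi$ for the hydrodynamic instability of Darrieus and Landau. For $b=0$ and $a>0$ this is the Kuramoto--Sivashinsky equation (K--S). We prove that the reduction is correct.

The starting point is the model of Near-Equidiffusional Flames (NEF) with its hydrodynamics \cite{S77,MS,MM}. The flame is the surface $x=\vp(t,y)$, where $y$ has $n=1$ or $2$ components, and the fresh gas fills $x<\vp$. Set $D=\partial_t+v\cdot\nabla$. The temperature $\theta$ and the reduced enthalpy $S$ satisfy
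\begin{align}
&\rho D\theta=\Delta\theta\quad(x<\vp),\qquad\quad \theta=1\quad(x\ge\vp),\label{heat}\\
&\rho DS=\Delta S-\alpha\Delta\theta\quad(x\ne\vp).\label{enthalpy}
\end{align}
The functions $\theta,S,v$ are continuous across the front, where the normal derivatives jump according to
\begin{equation}\label{jumps}
[\partial_{\mathbf n}\theta]=-e^S,\qquad[\partial_{\mathbf n}S]=\alpha[\partial_{\mathbf n}\theta].
\end{equation}
Density, velocity and pressure satisfy, in the sense of distributions in the whole channel,
\begin{equation}\label{NS}
\rho=\frac1{1+q\theta},\qquad\rho_t+\dv(\rho v)=0,\qquad\rho Dv+\nabla p=P\Delta v.
\end{equation}
Here $\alpha$ is the reduced Lewis number, $q$ the thermal expansion and $P>0$ the Prandtl number. The viscous term in $\nabla\dv v$ has been absorbed in $p$. As $x\to-\infty$ we require $\theta,S\to0$ and $v\to e_1$.

The walls are adiabatic and frictionless. We impose this by reflection: all unknowns are even about each wall, except the velocity component normal to it, which is odd. Sivashinsky's regime is
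\begin{equation}\label{scaling}
\alpha=1+a\e^2,\qquad q=b\e^3,\qquad 0<y_j<\ell_j/\e,\qquad \tau=\e^4t,\qquad\eta=\e y.
\end{equation}

Let $\one$ be the indicator function of the negative half-line. The planar flame is $\vp=0$ and
\[
\theta^0=\min(e^x,1),\quad S^0=\alpha xe^x\one,\quad v^0=(1+q\theta^0)e_1,\quad p^0=q(P\theta^0_x-\theta^0).
\]
We flatten the front by $z=x-\vp(t,y)$ and write
\[
\theta=\theta^0(z)+u,\quad S=S^0(z)+\alpha(u+h),\quad v=v^0(z)+w,\quad p=p^0(z)+\Pi.
\]
The unknowns are now $\vp$ and $U=(u,h,w,\nabla\Pi)$.

Earlier rigorous derivations for fronts concern simplified models without fluid motion. Brauner, Hulshof and Lorenzi \cite{BHL} obtained K--S on a fixed interval of slow time from a Stefan problem, after making the temperature equation quasi-steady and linear. Their small parameter is our $\e^2$. With Sivashinsky \cite{BHLS}, they treated \eqref{heat}--\eqref{jumps} for $q=0$ and $n=1$ under the same simplifications, and left the time derivatives for later work. Other reduced models are handled in \cite{BFHS,BLSX,BHuL,AHW}; see the survey \cite{B16}, and \cite{vB} for the complex Ginzburg--Landau equation. The instability of the planar flame in the unsimplified problem with $q=0$ is proved in \cite{BL}. We know of no earlier derivation of K--S from that problem, nor of \eqref{S} from a model containing the equations of motion of the gas.

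To state the result we use norms defined in Section \ref{sec-spaces}. The bound
\begin{equation}\label{regime}
\e^{-4}|\vp|_*+\|U\|\le A
\end{equation}
says that $\vp_t,\nabla^2\vp,u,h$ are of order $\e^4$ and that $w,\nabla\Pi$ are of order $\e^6$. An \emph{initial state of size $M$ with profile $\Phi_0$} is any solution on $-1\le t\le0$ with these orders of magnitude and with $\vp=\e^2\Phi_0(\e y)+O(\e^4)$; see Definition \ref{def-state}. Prescribing the data on a short interval takes care of the compatibility conditions. Every smooth profile has such states (Remark \ref{rem-states}), and $u,h,w$ need not be close to their quasi-steady values. We write $\mathbb A^m$ for the Wiener space with $m$ derivatives.

\begin{main}
Let $n\in\{1,2\}$, $P>0$, $M\ge2$ and $|a|,|b|,\ell_j,1/\ell_j\le M$. Consider Problem \eqref{heat}--\eqref{scaling} with an initial state of size $M$ and profile $\Phi_0$.
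\begin{enumerate}[\rm(i)]
\item Let $\Phi\in C([0,T];\mathbb A^4)$ solve \eqref{S} with $\Phi(0)=\Phi_0$. There are $\e_0,C>0$, depending only on $P,M,T$ and the norm of $\Phi$, such that for $\e\le\e_0$ the state extends to a solution up to $t=T/\e^4$. It satisfies \eqref{regime} with $A=C$ and, for $0\le\tau\le T$,
\begin{equation}\label{error}
|\vp(t,y)-\e^2\Phi(\tau,\eta)|\le C\e^3,\qquad|\nabla\vp(t,y)-\e^3\nabla\Phi(\tau,\eta)|\le C\e^4.
\end{equation}
\item Let $n=1$. There are exponents $N_0>N_1$, depending only on $P$, such that the following holds with $C=M^{N_1}$ whenever $\e\le M^{-N_0}$. The state extends to a solution for all $t\ge0$, which satisfies \eqref{regime} with $A=C$. There is a function $\Psi(\tau,\eta)$ such that, for all $\tau\ge0$,
\begin{gather*}
|\vp-\e^2\Psi|+|\vp_y-\e^3\Psi_\eta|\le C\e^4,\\
\Big|\Psi_\tau+4\Psi_{\eta\eta\eta\eta}+a\Psi_{\eta\eta}+\frac12\Psi_\eta^2-\frac b2\Lambda\Psi\Big|\le C\e .
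\end{gather*}
For each $\tau_1\ge0$, the solution of \eqref{S} with $\Phi(\tau_1)=\Psi(\tau_1)$ satisfies \eqref{error} for $\tau\ge\tau_1$, with constant $Ce^{C(\tau-\tau_1)}$. Finally, fix $a,b,\ell_1,M$ and let $\mathscr A$ be the global attractor for the slope $\Phi_\eta$ in \eqref{S}. Then, uniformly in the initial state,
\begin{equation}\label{attractor}
\lim_{\e\to0}\ \limsup_{t\to+\infty}\ \operatorname{dist}_{L^2}\big(\e^{-3}\vp_y(t,\cdot/\e),\mathscr A\big)=0.
\end{equation}
\end{enumerate}
In both cases no other extension satisfies the same bound \eqref{regime}.
\end{main}

In the long run the reduction to the front becomes exact.

\begin{theorem}\label{thm-ode}
Let $n=1$, let $a,b,\ell_1,M$ be as above, and let $\mathscr B$ be the set of solutions on $-\infty<t<+\infty$ which satisfy \eqref{regime}. Suppose that $\e$ is less than a suitable negative power of $M+A$. Then there is an integer $J$, bounded by a power of $M+A$, such that on $\mathscr B$ the first $J$ nonconstant cosine coefficients of $\vp(t,\cdot)$ determine $U(t)$, and determine $\vp(t,\cdot)$ up to a constant. They solve an autonomous Lipschitz differential equation in $\R^J$, the same for all elements of $\mathscr B$.

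If $A$ is a large enough power of $M$, every solution in part {\rm(ii)} approaches $\mathscr B$. Precisely, for any $t_m\to+\infty$, a subsequence of its time translates by $t_m$ converges locally uniformly, up to translations in $x$, to an element of $\mathscr B$.
\end{theorem}

The limits of large activation energy and zero Mach number are built into the model and are not justified here. We have not tried to compute $N_0$ and $N_1$. In part (ii), the restriction $n=1$ serves only to bound the solutions of the limit equation.

Section \ref{sec-spaces} introduces the function spaces, and Section \ref{sec-ansatz} explains the orders of magnitude. In Section \ref{sec-equiv} we eliminate $U$ and reach a self-consistent equation for $\vp$, which is solved in Section \ref{sec-solve} under an a priori bound. Section \ref{sec-proof} supplies this bound and proves the theorems. The linear estimates are collected in the appendix.

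\section{Notation and function spaces}\label{sec-spaces}
\subsection{Notation}
All functions have the symmetries described above. We write $f=\sum_k f_ke^{ik\cdot y}$, where $k_j\in(\pi\e/\ell_j)\mathbb Z$, and set $k^2=|k|^2$ and $\kk=(1+k^2)^{1/2}$. A nonzero $k$ satisfies $|k|\ge\pi\e/M$. For functions of $\eta$, with wave number $\xi=k/\e$, we set $\|\Phi\|_{\mathbb A^m}=\sum\langle\xi\rangle^m|\Phi_\xi|$.

We identify operators with their symbols, $\lambda$ standing for $\partial_t$, and put
\begin{equation}\label{symbols}
\begin{gathered}
s=\lambda+k^2,\qquad X=\sqrt{1+4s},\qquad\nu=\frac{1+X}2,\\
K=\lambda+4k^4,\qquad d=\lambda+\frac{4s^2}\nu .
\end{gathered}
\end{equation}
Thus $s=\nu(\nu-1)$. We also set $L=\partial_t+\partial_z-\Delta$ and $L_P=\partial_t+\partial_z-P\Delta$.

Unless stated otherwise, $C$ denotes a quantity bounded by a power of $M+A$, where $A\ge1$ is the a priori bound in force and the exponent depends only on $P$. We always assume that $\e$ is \emph{small}, meaning $C\e\le1$ for finitely many such $C$. These conventions are unchanged when $A$ is replaced by a power of $M+A$.

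\subsection{Function spaces}
Let $Y$ be the space of bounded functions of $z$ which are continuous except for a possible jump at $0$ and tend to $0$ at $-\infty$, with the sup-norm. We use the weighted versions $Y_e=e^{z/2}Y$, as in \cite{BHL}, and $Y_c=e^{-|z|/2}Y$.

Let $j\ge-1$ be an integer and let $f$ depend on $y$ and on $t$ in a closed interval of length at least one, with values in one of these spaces or in $\R$. We say that $f$ is \emph{at level $j$} if
\begin{equation}\label{norm}
\|f\|_j=\sum_k\Big(\kk^{j+3/2}\sup_t\|f_k(t)\|+[f_k]_{(j+3/2)/2}\Big)<\infty,
\end{equation}
where $[\,\cdot\,]_\beta$ is the H\"older seminorm of the noninteger order $\beta$ in $t$. Summing over $k$ after taking the supremum in $t$ is a device from \cite{DR}. By interpolation, $\nabla_y$ lowers the level by one and $\partial_t$ by two. Moreover $\|fg\|_j\le C\|f\|_j\|g\|_j$, since $\langle k+k'\rangle\le2\kk\langle k'\rangle$.

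The following spaces carry their natural norms.
\begin{itemize}
\item $\mathscr T$: the functions $f,f_z,f_{zz}$ (derivatives taken for $z\neq0$) have values in $Y_e$ and are at levels $2,1,0$.
\item $\mathscr V$: the function $w$ is continuous in $z$, and $w,w_z$ have values in $Y$ and are at levels $1,0$.
\item $\mathscr F$: the distributions $f^0+\partial_zf^1$, where $f^0,f^1$ have values in $Y$ and are at levels $-1,0$. The norm is the infimum over such decompositions.
\item $\mathscr F_c$: the same with $Y_c$ in place of $Y$.
\end{itemize}
Because the norms in $z$ are sup-norms, traces at $z=0^\pm$ lose no regularity. We set
\begin{gather*}
|\vp|_*=\|\vp_t\|_0+\|\Delta\vp\|_0,\\
\|U\|=\e^{-4}(\|u\|_{\mathscr T}+\|h\|_{\mathscr T})+\e^{-6}(\|w\|_{\mathscr V}+\|\nabla\Pi\|_{\mathscr F}).
\end{gather*}
A single mode $k\ne0$ satisfies $\|\vp\|_2\le C\kk^2k^{-2}|\vp|_*$. Hence, in general,
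\begin{equation}\label{slope}
\|\nabla\vp\|_1+\|\Lambda\vp\|_1\le C\e^{-1}|\vp|_*.
\end{equation}

A norm \emph{with weight $\gamma$} is obtained by multiplying by $e^{-\gamma t}$ each function of which a norm \eqref{norm} is taken. Unless stated otherwise,
\[
|\gamma|\le\gamma_0:=\min(P,1)\,\e^2/M^2 .
\]
Then \eqref{slope} still holds, and so does the product estimate, with the weight on one factor only.

\begin{definition}\label{def-state}
A \emph{solution} is a pair $(\vp,U)$, with $|\vp|_*+\|U\|<\infty$, which satisfies \eqref{heat}--\eqref{NS}. Let $\|\Phi_0\|_{\mathbb A^6}\le M$ and $\vp_0(y)=\e^2\Phi_0(\e y)$. An \emph{initial state of size $M$ with profile $\Phi_0$} is a solution on $[-1,0]$ such that $\|\vp-\vp_0\|_2\le M\e^4$ and $\|U\|\le M$.
\end{definition}

Apart from initial states, we work on an interval $I$ which is $\R$ or a half-line $(-\infty,t_1]$.

\section{Formal Ansatz}\label{sec-ansatz}
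This section is heuristic and is not used in the proofs. If $\vp=\e^2\Phi(\tau,\eta)$, then slope, curvature and $\vp_t$ have orders $\e^3$, $\e^4$ and $\e^6$. At order $\e^4$ the fresh gas obeys
\[
u_z-u_{zz}=-e^z\Delta\vp,\qquad h_z-h_{zz}=-u_z-ze^z\Delta\vp,
\]
whence $u_z(0^-)=h(0)=\Delta\vp$. To this order the first condition in \eqref{jumps} is $u_z(0^-)=h(0)$, which holds for every $\vp$. The equation for the front therefore arises at order $\e^6$.

The gas enters at this order too. The pressure drops by $q$ across the flame, and on a tilted flame this acts as a tangential force $-q\nabla\vp\,\delta_0(z)$. The inviscid steady response has $w_1=\frac q2\Lambda e^{-|z|\Lambda}\vp$, which gives the right-hand side of \eqref{S}.

The difficulty is that the wake of the flame is damped only at rate $\e^2$. Inverting the Oseen operator costs $\e^{-2}$, and this would raise neglected terms of order $\e^7$ above the retained ones. We shall see that those terms are concentrated in the flame, where the inversion costs nothing, while the terms spread over the wake are of order $\e^9$.

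\section{An equivalent problem}\label{sec-equiv}
As in \cite{BHLS}, we regard $\vp$ as given, solve every equation except the first one in \eqref{jumps}, and read that condition as an equation for $\vp$.

Assume \eqref{regime}. We write $f=O(\e^j)$, for a quantity depending on $(\vp,U)$, if $\|f\|\le C\e^j$ and if, for any two such pairs,
\begin{equation}\label{Lip}
\|f-\tilde f\|\le C\e^j\big(\e^{-4}|\vp-\tilde\vp|_*+\|U-\tilde U\|\big)\quad\text{with every weight }|\gamma|\le\gamma_0 .
\end{equation}
Positive weights are used only when the two pairs coincide for $t\le-1$, and negative weights only when $I\ne\R$, so these norms are finite. Orders add under multiplication.

\subsection{The equations in the fixed domain}
Let $\g=(0,\nabla\vp)$, $G=|\nabla\vp|^2$ and $w=(w_1,w')$. By \eqref{slope}, $\g=O(\e^3)$ and $G=O(\e^6)$ at level $1$. In the variables $(t,z,y)$ the gradient becomes $\nabla^\vp=\nabla-\g\partial_z$, and
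\begin{gather*}
\Delta^\vp f=\Delta f+\partial_z(Gf_z-2\nabla\vp\cdot\nabla_yf-f\Delta\vp),\\
\rho D=\rho\partial_t+\rho w'\cdot\nabla_y+m\partial_z,\qquad m=\rho(v_1-\vp_t-\g\cdot w).
\end{gather*}
Expand $\rho$ in a geometric series and use $\rho(1+q\theta^0)=1-q\rho u$. At level $0$, with the sup-norm in $z$,
\[
\rho=1+O(\e^3),\qquad m=1+w_1-\vp_t+O(\e^7).
\]

The function $H=S/\alpha-\theta$ solves $\rho DH-\Delta^\vp H=-\rho D\theta$ for $z\ne0$. The second condition in \eqref{jumps} says that $H$ is $C^1$ across the front. We have $H=H^0+h$ with $H^0_z=ze^z\one$. Consequently \eqref{heat} and \eqref{enthalpy} become
\begin{align}
&Lu+w_1e^z=(\vp_t-\Delta\vp+G)e^z+O(\e^7),\qquad z<0,\label{eq-u}\\
&Lh+u_t+u_z+w_1(z+1)e^z\one=\big((\vp_t+G)(z+1)-z\Delta\vp\big)e^z\one+O(\e^7).\label{eq-h}
\end{align}
Here $u$ is continuous and vanishes for $z\ge0$, and $h$ is $C^1$ in $z$. The remainders are at level $0$ with values in $Y_e$. They are sums of the terms
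\[
(\rho-1)f_t,\quad\rho w'\cdot\nabla_yf,\quad(m-1)f_z,\quad(\Delta^\vp-\Delta)f\qquad(f=u,h),
\]
and of $m-1-w_1+\vp_t$ multiplied by $e^z\one$ or $ze^z\one$.

Next, $p^0_z=q\omega$, where $\omega=P\partial_z(e^z\one)-e^z\one$ is a measure of total mass $-1$. The momentum equation becomes
\begin{equation}\label{eq-w}
L_Pw+\nabla\Pi=q\g\omega+f_c+f_w,
\end{equation}
where
\begin{align*}
f_c&=(1-m)v^0_z-Pv^0_z\Delta\vp+P\partial_z(Gv^0_z),\\
f_w&=(1-\rho)w_t+(1-m)w_z-\rho w'\cdot\nabla_yw+P(\Delta^\vp-\Delta)w+\g\Pi_z.
\end{align*}
Term by term,
\begin{equation}\label{orders}
f_c=O(\e^7)\ \text{in }\mathscr F_c,\qquad f_w=O(\e^9)\ \text{in }\mathscr F.
\end{equation}

Finally, given \eqref{heat}, conservation of mass is equivalent to $\nabla^\vp\cdot v=q\one\Delta^\vp\theta$. This means $\dv w=q\beta+\partial_z(\g\cdot w)$, where
\[
\beta=\one(\Delta^\vp\theta-e^z)=\one\dv\Gamma,\qquad\Gamma=\nabla^\vp\theta-(\g\cdot\nabla^\vp\theta+e^z)e_1 .
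\]
In $z<0$, with values in $Y_c$, we have $\beta=-e^z\Delta\vp+O(\e^4)$ at level $0$ and $\Gamma=-\g e^z+O(\e^4)$ at level $1$. With the right inverse $\mathcal I$ of the divergence from Lemma \ref{lem-div}, we obtain
\begin{equation}\label{eq-div}
\dv w=\dv w^\sharp,\qquad w^\sharp=q\,\mathcal I\beta+(\g\cdot w)e_1=-q\,\mathcal I(e^z\one\Delta\vp)+O(\e^7)\ \text{in }\mathscr V.
\end{equation}
By the same lemma, the explicit term in the last expression is $O(\e^6)$ in $\mathscr V$, and it is $O(\e^7)$ at level $0$.

\subsection{Elimination of $U$}
To accommodate initial states, we add given sources $F_1,F_2,F_3$ to the right-hand sides of \eqref{eq-u}, \eqref{eq-h}, \eqref{eq-w}, and a source $F_4$ to $w^\sharp$. They are supported in $-1\le t\le0$ and satisfy
\begin{equation}\label{sources}
\|F_1\|_0+\|F_2\|_0\le A\e^4\ \ (\text{values in }Y_e),\qquad\|F_3\|_{\mathscr F}+\|F_4\|_{\mathscr V}\le A\e^6 .
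\end{equation}
We call these four equations the \emph{bulk system}.

Its left-hand side is linear and triangular: one finds $(w,\nabla\Pi)$ by Lemma \ref{lem-oseen}, and then $u$ and $h$ by Lemma \ref{lem-mult}. Let $U^F$ be the solution of this linear system when only the sources are kept on the right. Let $U^\vp$ be the solution when only the explicit terms in $\vp$ are kept. Those lemmas give $\|U^F\|\le C$ and $U^\vp=O(1)$.

The same lemmas with negative weights show that $U^F$ decays. With $c$ the constant fixed in the appendix,
\begin{equation}\label{decay}
(u^F,h^F)=f'+f'',\qquad\|e^{ct/2}f'\|_{\mathscr T}\le C\e^4,\qquad\|e^{\gamma_0t}f''\|_{\mathscr T}\le C\e^6,
\end{equation}
where $f'$ is generated by $F_1,F_2$ and $f''$ by $F_3,F_4$.

\begin{prop}\label{prop-bulk}
Let $|\vp|_*\le A\e^4$. The bulk system has a solution
\[
U[\vp]=U^F+U^\vp+\mathcal U,
\]
where every component of $\mathcal U$ is $O(\e^7)$ as a function of $\vp$ alone. Any solution with $\|U\|\le A$ equals $U[\vp]$. The values of $U[\vp]$ up to any time depend only on $\vp$ and $F$ up to that time.
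\end{prop}

\begin{proof}
The system reads $U=U^F+U^\vp+\mathcal U(\vp,U)$, where $\mathcal U$ is the linear response to the remainders. Work in the ball of radius $A+2\|U^F\|+2\|U^\vp\|$. By \eqref{orders}, \eqref{eq-div} and Lemma \ref{lem-oseen}, the fluid components of $\mathcal U$ are $O(\e^7)+\e^{-2}O(\e^9)$. The thermal components are then $O(\e^7)$ as well. So $\mathcal U=O(\e)$ in the norm $\|\cdot\|$, and the contraction principle applies.

With any weight, \eqref{Lip} gives
\[
\|U-\tilde U\|\le C\e^{-4}|\vp-\tilde\vp|_*+C\e\|U-\tilde U\|.
\]
Hence the term $\|U-\tilde U\|$ can be omitted in \eqref{Lip} from now on. The last claim follows from uniqueness on half-lines.
\end{proof}

\subsection{The Darrieus--Landau term}
\begin{lemma}\label{lem-DL}
Let $W=\frac q2\Lambda\vp$. Then $w_1^\vp=W+(1+|z|)\,O(\e^7)$ at level $0$.
\end{lemma}

\begin{proof}
We use the operators $\mathbb P,\mathbb Q,\mathcal O$ of Lemma \ref{lem-oseen}. The contribution of \eqref{eq-div} is $O(\e^7)$ at level $0$, so only $\mathcal O\mathbb P(q\g\omega)$ matters. It has no zero mode. The first component of $\mathbb P(q\g\omega)$ is $E_z$, where
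\[
\Delta E=-q\omega\Delta\vp,\qquad E_k=-\frac q2|k|\vp_k\;\big(e^{-|k||\cdot|}*\omega\big).
\]
Since $\omega$ has mass $-1$ and $|e^{-|k||z-z'|}-1|\le|k|(|z|+|z'|)$, we get
\[
\|(E-W)/(1+|z|)\|_0\le C|q|\,\|\Delta\vp\|_0 .
\]
Moreover $\mathcal OE_z=E-\mathcal O(E_t-P\Delta E)$. Each mode of $E_t$ is $q\partial_t\vp_k$ times a function of $z$ with bounded $L^1$-norm. Each mode of $\Delta E$ is $qk^2\vp_k$ times a finite measure. By \eqref{green},
\[
\|\mathcal O(E_t-P\Delta E)\|_0\le C|q|\,|\vp|_*\le C\e^7 .
\]
These estimates are linear in $\vp$ and hold with weights.
\end{proof}

\subsection{A self-consistent equation for the front}
Since $u=0$ at $z=0$, the first condition in \eqref{jumps} is $\mathcal E[\vp]=0$, where
\[
\mathcal E[\vp]=\alpha h(0)-\log\big(1+u_z(0^-)\big)-\tfrac12\log(1+G),\qquad U=U[\vp].
\]
Put
\[
\mathcal N(\vp)=a\e^2\Delta\vp+\frac12|\nabla\vp|^2-\frac q2\Lambda\vp .
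\]
Then $K\vp+\mathcal N(\vp)=0$ is Equation \eqref{S} for $\vp=\e^2\Phi(\tau,\eta)$.

\begin{theorem}\label{thm-front}
For $|\vp|_*\le A\e^4$ we have, at level $-1$,
\begin{equation}\label{front}
X^2\mathcal E[\vp]=d\vp+\mathcal N(\vp)-\mathcal R+s\mathcal M_1+k^2\mathcal M_2+f_F .
\end{equation}
Here $f_F=X^2(\alpha h^F(0)-u^F_z(0^-))$ is independent of $\vp$. The terms $\mathcal R=O(\e^7)$ and $\mathcal M_1,\mathcal M_2=O(\e^6)$ are at level $1$ and depend only on the past of $\vp$.
\end{theorem}

As $X^2$ is invertible, for $F=0$ the whole problem is equivalent, in the class \eqref{regime}, to the vanishing of the right-hand side of \eqref{front}.

\begin{proof}
Let $Z=G-W$ and $\Xi=s\vp+Z$. By Proposition \ref{prop-bulk} and Lemma \ref{lem-DL}, the pair $(u-u^F,h-h^F)$ differs by $O(\e^7)$ in $\mathscr T$ from the solution of
\[
L\bar u=\Xi e^z\quad(z<0),\qquad L\bar h=\big(\Xi(z+1)-k^2\vp\big)e^z\one-\bar u_t-\bar u_z .
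\]
In terms of symbols, $\bar u=\Xi(e^z-e^{\nu z})/s$ for $z<0$. Hence
\[
\bar u_z(0^-)=-\frac\Xi\nu,\qquad\int_{-\infty}^0e^{(\nu-1)z}(\lambda\bar u+\bar u_z)\,dz=\frac{\lambda+1-\nu}{\nu^2X}\,\Xi .
\]
By Formula \eqref{trace},
\[
X\bar h(0)=\frac{\nu-1}{\nu^2}\,\Xi-\frac{k^2}\nu\vp-\frac{\lambda+1-\nu}{\nu^2X}\,\Xi .
\]
Using $X=2\nu-1$ and $s=\nu(\nu-1)$, we find
\begin{align*}
X^2\bar h(0)&=\Big(\frac{s^2}{\nu^2}-k^2\Big)\vp+\frac{s+k^2}{\nu^2}Z,\\
X^2\big(\bar h(0)-\bar u_z(0^-)\big)&=d\vp+\Big(1+\frac{4s}\nu+\frac{k^2}{\nu^2}\Big)Z .
\end{align*}
In these formulae $\vp$ occurs only through $\vp_t$ and $\Delta\vp$, so its mean may be unbounded.

Linearizing the logarithms in $\mathcal E$ costs $O(\e^8)$ at level $1$. The contribution of $Z$ to $(\alpha-1)\bar h(0)$ has the same order. Let $-\mathcal R$ be the sum of these errors and the earlier $O(\e^7)$ error in $\mathcal E$. Multiplying by $X^2=1+4s$, we obtain \eqref{front} with
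\[
\mathcal M_1=a\e^2\nu^{-2}s\vp+4\nu^{-1}Z-2G-4\mathcal R,\qquad\mathcal M_2=\nu^{-2}Z .\qedhere
\]
\end{proof}

\section{Solving the front equation}\label{sec-solve}
\subsection{The initial state as a source}\label{sub-initial}
Fix a smooth function $\chi(t)$ equal to $0$ for $t\le-3/4$ and to $1$ for $t\ge-1/2$. Let $U_0=U[\vp_0]$ and $\mathcal E_0=\mathcal E[\vp_0]$, both computed with $F=0$. By uniqueness they are independent of $t$.

Given an initial state $(\vp,U)$, define on $(-\infty,0]$
\[
\vp^*=\vp_0+\chi(\vp-\vp_0),\qquad U^*=U_0+\chi(U-U_0).
\]
This pair solves the bulk system with sources equal to its residuals, where for \eqref{eq-div} we take $F_4=\mathbb Q(w-w^\sharp)$. These sources are supported in $[-3/4,-1/2]$ and satisfy \eqref{sources} with $A$ a power of $M$. The function $F_0=\mathcal E[\vp^*]$ vanishes on $[-1/2,0]$. After extension by zero it satisfies
\begin{equation}\label{F0}
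\|F_0\|_1\le A\e^4,\qquad F_0=\mathcal E_0\ \ (t\le-1),\qquad F_0=0\ \ (t\ge0).
\end{equation}

For any data satisfying \eqref{sources} and \eqref{F0} we consider the problem
\begin{equation}\label{problem}
\mathcal E[\vp]=F_0\ \text{ on }I,\qquad\vp=\vp_0\ \text{ for }t\le-1 .
\end{equation}

\begin{lemma}\label{lem-unique}
Problem \eqref{problem} has at most one solution with $|\vp|_*\le A\e^4$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm-front}, the difference $V$ of two solutions satisfies, with any weight,
\begin{equation}\label{difference}
\|dV\|_{-1}\le C\e^2|V|_* .
\end{equation}
Take $\gamma=\sigma\e^4$. Lemma \ref{lem-d}(b) gives $|V|_*\le C\sigma^{-1/2}|V|_*$, and we choose $\sigma=4C^2$.
\end{proof}

So, if the data come from an initial state, a solution of \eqref{problem} in this class equals $\vp^*$ for $t\le0$. It therefore extends the state, and no other extension satisfies \eqref{regime}.

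\subsection{Slow and fast parts}
We look for $\vp=\psi+\zeta_0+\zeta$, where $\psi=\vp_0$ and $\zeta_0=\zeta=0$ for $t\le-1$. The slow part $\psi$ is measured by
\[
|\psi|_{**}=\|\psi_t\|_0+\|\Delta^2\psi\|_0,\qquad\text{so that}\quad|\psi|_*\le C\e^{-2}|\psi|_{**}.
\]
The identities $s^2=s\lambda+k^2\lambda+k^4$ and $1-1/\nu=s/\nu^2$ give
\[
d\psi=K\psi+s\mathcal M_3+k^2\mathcal M_4,\qquad\mathcal M_4=4\nu^{-1}\psi_t,\quad\mathcal M_3=\mathcal M_4-4\nu^{-2}\Delta^2\psi .
\]
Both $\mathcal M_3$ and $\mathcal M_4$ are bounded at level $1$ by $C|\psi|_{**}$.

If $f$ is independent of $t$ for $t\le-1$, set $f^\flat=f-(1-\chi)f|_{t=-1}$. Then
\begin{align*}
X^2(\mathcal E[\vp]-F_0)={}&\big(K\psi+\mathcal N(\vp)-\mathcal R\big)^\flat+d(\zeta_0+\zeta)\\
&+s(\mathcal M_1+\mathcal M_3)^\flat+k^2(\mathcal M_2+\mathcal M_4)^\flat+f_F+f_*,
\end{align*}
where $f_*$ collects $-X^2F_0$ and the terms removed by $\flat$. The function $f_*$ depends only on the data, and $\|f_*\|_{-1}\le C\e^4$. It vanishes for $t\ge0$, because $s$ and $X^2$ are differential operators. It vanishes for $t\le-1$, because all other terms in the identity do.

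Define the initial layer by $\zeta_0=-d^{-1}(f_F+f_*)$. By \eqref{decay} and Lemma \ref{lem-d}(c),
\begin{equation}\label{layer}
\|\zeta_0\|_2\le C(\e^4+\gamma_0^{-1}\e^6)\le C\e^4 .
\end{equation}
Problem \eqref{problem} is now satisfied provided that
\begin{align}
&K\psi+\mathcal N(\psi)=r+(1-\chi)\big(K\vp_0+\mathcal N(\vp_0)\big),\label{slow}\\
&r=\mathcal R^\flat+\mathcal N(\psi)-\mathcal N(\vp)+a\e^2\Delta\zeta_0,\label{eq-r}\\
&\zeta=-d^{-1}s(\mathcal M_1+\mathcal M_3)^\flat-d^{-1}k^2\big((\mathcal M_2+\mathcal M_4)^\flat-a\e^2\zeta_0\big).\label{eq-zeta}
\end{align}

\subsection{The slow equation}
Call $r$ \emph{admissible} if it vanishes for $t\le-1$ and $\|r\|_0\le\e^{13/2}$. Write $\psi=\e^2\Psi(\tau,\eta)$. Then \eqref{slow} is Equation \eqref{S} for $\Psi$, with $\Psi(-\e^4)=\Phi_0$ and with a force $g$ such that $\sum_\xi\sup_\tau|g_\xi|\le C$. For $\tau\ge0$ we have $g=\e^{-6}r$.

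\begin{lemma}\label{lem-slow}
For admissible $r$, Equation \eqref{slow} has a unique solution, which continues as long as $\|\nabla\Psi\|_{L^2}$ stays bounded. If $\|\nabla\Psi\|_{L^2}\le A$ on $I$, then
\begin{equation}\label{slow-bounds}
\sum_\xi\Big(|\xi|^4\sup_\tau|\Psi_\xi|+\sup_\tau|\partial_\tau\Psi_\xi|\Big)\le C,\qquad|\psi|_{**}\le C\e^6 .
\end{equation}
There is $\sigma\le C$ such that two such solutions satisfy $|\psi-\tilde\psi|_{**}\le C\|r-\tilde r\|_0$ with weight $\sigma\e^4$.
\end{lemma}

\begin{proof}
On an interval of length $T_0\le1$, Duhamel's integral gains the factor $\min(T_0,|\xi|^{-4})\le 2T_0^{1/2}\langle\xi\rangle^{-2}$. The remaining terms of the equation lose at most two derivatives. This gives local existence and uniqueness in the norm $\sum\langle\xi\rangle^4\sup_\tau|\Psi_\xi|$.

Let $B_j=\sum|\xi|^j\sup_\tau|\Psi_\xi|$ on a compact interval of existence. Duhamel's formula gives
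\[
B_4\le C(1+B_2+B_1+B_1^2).
\]
For $N\ge1$, splitting at $|\xi|=N$ gives $B_1\le CN^n+N^{-3}B_4$. Since $n\le2$, it follows that $B_1\le C(1+B_4)^{2/5}$. Also $B_2\le B_1^{2/3}B_4^{1/3}$. Therefore $B_4\le C$. This proves the continuation criterion and, by the equation, the first bound in \eqref{slow-bounds}.

The inequality $[f]_{3/4}\le2\sup|f|^{1/4}\sup|f_t|^{3/4}$ now yields $\|\nabla\psi\|_0\le C\e^3$. For $k\neq0$, the operator $K^{-1}$ is convolution with $e^{-4k^4t}\mathbf 1_{t>0}$, so $\lambda K^{-1}$ and $k^4K^{-1}$ are bounded at level $0$. Apply this to each mode of \eqref{slow}, and absorb the second-order term by means of $\e^2k^2\le\vartheta k^4+\vartheta^{-1/2}\e^3|k|$ with $\vartheta=1/C$. The zero mode of $\psi_t$ is read from the equation. Summing over $k$ gives $|\psi|_{**}\le C\e^6$.

In the same way, $V=\psi-\tilde\psi$ satisfies, with weight $\gamma=\sigma\e^4$,
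\[
\|V_t\|_0+\|(k^4+\gamma)V\|_0\le C\|r-\tilde r\|_0+C\|(\e^2k^2+\e^3|k|)V\|_0 .
\]
For $\sigma\ge1$ we have $\e^2k^2+\e^3|k|\le2\sigma^{-1/2}(k^4+\gamma)$. So the last term is absorbed when $\sigma$ is large.
\end{proof}

\subsection{The fixed point}
\begin{theorem}\label{thm-fixed}
Suppose that, for every admissible $r$, the solution of \eqref{slow} satisfies $\|\nabla\Psi\|_{L^2}\le A$ as long as it exists in $I$. Then \eqref{problem} has a solution $\vp$ with $\e^{-4}|\vp|_*+\|U[\vp]\|\le C$. Moreover,
\[
\|\vp-\psi\|_2\le C\e^4,
\]
where $\psi$ solves \eqref{slow} with $\|r\|_0\le C\e^7$.
\end{theorem}

\begin{proof}
Put $\|\zeta\|'=\e^2\|\zeta\|_2+|\zeta|_*$. Consider the pairs $(r,\zeta)$ with $r$ admissible, $\zeta=0$ for $t\le-1$ and $\|\zeta\|'\le\e^5$. Measure their distance by
\[
\e^{-6}\|r-\tilde r\|_0+\e^{-5}\|\zeta-\tilde\zeta\|',\qquad\text{with weight }\sigma\e^4 .
\]
This metric space is complete, because the unweighted norms are lower semicontinuous. In this proof, $O(\e^j)$ refers to this distance.

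Given $(r,\zeta)$, solve \eqref{slow} and set $\vp=\psi+\zeta_0+\zeta$. By Lemma \ref{lem-slow} and \eqref{layer}, $\vp=O(\e^4)$ in $|\cdot|_*$. So $\mathcal R=O(\e^7)$ and $\mathcal M_1,\dots,\mathcal M_4,\e^2\zeta_0=O(\e^6)$ at level $1$. By Lemma \ref{lem-d}(a), the right-hand side of \eqref{eq-zeta} is $O(\e^6)$ in $\|\cdot\|'$.

With $\zeta_1=\zeta_0+\zeta$, the right-hand side of \eqref{eq-r} equals
\[
\mathcal R^\flat-a\e^2\Delta\zeta+\frac q2\Lambda\zeta_1-\nabla\psi\cdot\nabla\zeta_1-\frac12|\nabla\zeta_1|^2 .
\]
By \eqref{slope} and \eqref{layer}, $\nabla\zeta_1$ and $\Lambda\zeta_1$ are $O(\e^4)$. So this expression is $O(\e^7)$ at level $0$.

Thus \eqref{eq-r} and \eqref{eq-zeta} define a map of the space into itself, with Lipschitz constant $C\e$. Its fixed point satisfies $\|r\|_0\le C\e^7$ and $\|\zeta\|'\le C\e^6$, which gives the assertions.
\end{proof}

\section{Uniform existence and proof of the main results}\label{sec-proof}
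\subsection{A priori estimates}
Let $\Phi$ solve \eqref{S} and let $\Psi$ solve it with a force $g$, for $\tau\ge\tau_1$. Suppose that both gradients are bounded by $C$ in $\mathbb A^0$. The operator $e^{-4\tau\Delta^2}$ maps $\mathbb A^0$ into $\mathbb A^2$ with norm at most $1+\tau^{-1/2}$. Duhamel's formula and the singular Gronwall lemma give
\begin{equation}\label{gronwall}
\|(\Psi-\Phi)(\tau)\|_{\mathbb A^2}\le Ce^{C(\tau-\tau_1)}\Big(\|(\Psi-\Phi)(\tau_1)\|_{\mathbb A^2}+\sup\|g\|_{\mathbb A^0}\Big).
\end{equation}

The next lemma uses the background function method of \cite{NST}.

\begin{lemma}\label{lem-absorb}
Let $n=1$, and let $\Psi$ solve \eqref{S} with a force $g$. If $\sup_\tau\|g\|_{L^2}$ and the initial value of $\|\Psi_\eta\|_{L^2}$ are bounded by a power of $M$, then so is $\sup_\tau\|\Psi_\eta\|_{L^2}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_1$ and use $L^2$-norms on $(-\ell,\ell)$. Choose $\Theta\ge M^2$, bounded by a power of $M$, such that
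\[
4\xi^4-(|a|+2)\xi^2-|b||\xi|+\Theta\ge1\qquad\text{for all }\xi .
\]
Let $j$ be a standard even mollifier supported in $|\eta|\le(2\ell\Theta)^{-1}$. Let $B$ be the odd periodic function with $B'=2\Theta(1-2\ell j)$. The function $V=\Psi_\eta-B$ is odd, so $V(\eta)^2\le|\eta|\,\|V_\eta\|^2$, and hence
\[
\frac12\int B'V^2\ge\Theta\|V\|^2-\|V_\eta\|^2 .
\]
The differentiated equation gives
\begin{align*}
\frac12\frac d{d\tau}\|V\|^2&+4\|V_{\eta\eta}\|^2-a\|V_\eta\|^2-\frac b2\|\Lambda^{1/2}V\|^2+\frac12\int B'V^2\\
&=-\int gV_\eta-\int V\Big(4B''''+aB''-\frac b2\Lambda B+BB'\Big).
\end{align*}
The right-hand side is at most $\|V_\eta\|^2+\frac12\|V\|^2+C$. Therefore $\frac d{d\tau}\|V\|^2+\|V\|^2\le C$, with $C$ a power of $M$.
\end{proof}

\subsection{Proof of Main Theorem}
By Subsection \ref{sub-initial}, which also gives uniqueness, it suffices to solve \eqref{problem}.

(i) Here constants may also depend on $T$ and $\Phi$. Take $A\ge1+\sup\|\nabla\Phi\|_{L^2}$ and let $r$ be admissible. As long as $\|\nabla\Psi\|_{L^2}\le A$, the bounds \eqref{slow-bounds} hold. For $\tau\le0$ they give $\|\Psi-\Phi_0\|_{\mathbb A^0}\le C\e^4$ and, by interpolation with $\mathbb A^4$, $\|\Psi-\Phi_0\|_{\mathbb A^2}\le C\e^2$. For $0\le\tau\le T$, Estimate \eqref{gronwall} then gives
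\begin{equation}\label{compare}
\|\Psi-\Phi\|_{\mathbb A^2}\le C(\e^2+\e^{-6}\|r\|_0)\le C\e^{1/2}.
\end{equation}
So for small $\e$ the norm $\|\nabla\Psi\|_{L^2}$ never reaches $A$, and Theorem \ref{thm-fixed} applies on $(-\infty,T/\e^4]$. At the fixed point, \eqref{compare} improves to $C\e$. Together with $\|\vp-\psi\|_2\le C\e^4$, this is \eqref{error}.

(ii) By Lemma \ref{lem-absorb}, Theorem \ref{thm-fixed} applies on $\R$ with $A$ a power of $M$. This gives the global solution and the two inequalities for $\Psi$, with constants bounded by powers of $M$.

The solution $\Phi$ with $\Phi(\tau_1)=\Psi(\tau_1)$ is global, and $\Phi_\eta$ is bounded by $C$ in $\mathbb A^0$. This follows from Lemma \ref{lem-absorb} and the first part of the proof of Lemma \ref{lem-slow}. So \eqref{gronwall} gives the comparison for $\tau\ge\tau_1$.

By the proof of Lemma \ref{lem-absorb}, the equation for the odd function $\Phi_\eta$ has an absorbing ball in $L^2$. By parabolic smoothing it has a compact global attractor $\mathscr A$, see \cite[Chapters I and III]{temam}. The slopes $\Psi_\eta(\tau_1)$ lie in a ball independent of $\e$ and $\tau_1$. Given $\vartheta>0$, there is $T$ such that the flow of \eqref{S} carries this ball, in time $T$, to within $\vartheta$ of $\mathscr A$. For $\tau\ge T$ the distance in \eqref{attractor} is then at most $\vartheta+Ce^{CT}\e$. This proves \eqref{attractor}.\qed

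\begin{rem}\label{rem-states}
Initial states exist for every profile. Take any $F$ satisfying \eqref{sources} with $A=M$, and $F_0=(1-\chi)\mathcal E_0$. The proof of (i), with $T=\e^4$, gives a solution of \eqref{heat}--\eqref{NS} on $0\le t\le1$. After a time shift it is an initial state with profile $\Phi_0$, of size bounded by a power of $M$. The term $U^F$ can be as large as $U^\vp$. When $F=0$ we call the state \emph{prepared}.
\end{rem}

\begin{rem}
For $q=0$ and $w=0$ we have the classical NEF model. Lemma \ref{lem-oseen} is not needed, so (i) holds for periodic fronts without symmetry.

For prepared states the error in $\vp$ then improves to $C\e^4$, which is the rate found in \cite{BHL,BHLS} for quasi-steady models. Indeed, \eqref{front} gives $\|\mathcal E_0\|_1\le C\e^6$, so $\|\zeta_0\|_2\le C\e^6$ and $|\vp-\psi|_*\le C\e^6$. Since $\|\nabla\Delta\psi\|_0\le C\e^5$, the functions $\nabla_yu_z$ and $\nabla_yh_z$ are bounded by $C\e^5$ at level $0$. The remainders in \eqref{eq-u} and \eqref{eq-h}, and hence $r$, are then bounded by $C\e^8$. Now use \eqref{compare}.
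\end{rem}

\subsection{Proof of Theorem \ref{thm-ode}}
We use a spectral gap argument, as in \cite{FST}. Let $V=\vp-\tilde\vp$ be the difference of two fronts in $\mathscr B$, restricted to $t\le0$. It satisfies \eqref{difference}. By Lemma \ref{lem-d},
\[
(\partial_t+\kappa_k)V_k=f_k,\qquad\|f\|_0\le C\e^2|V|_*\quad\text{with weight }-\gamma,\ \ 0<\gamma\le\gamma_0 .
\]
Let $k_1=\pi\e/\ell_1$ and $\gamma=4k_1^4(J+\frac12)^4$. If $\e$ is small in terms of $J$, then $|\kappa_k-\gamma|\ge J^3k_1^4$ for $|k|\le2Jk_1$, and $\kappa_k\ge2\gamma$ for the other modes. Therefore
\[
\frac{k^2}{|\kappa_k-\gamma|}\le\frac C{J\e^2}\qquad\text{for all }k,
\]
with $C$ independent of $J$.

Integrate the modes $|k|>Jk_1$ forward from $-\infty$, and the modes $0<|k|\le Jk_1$ backward from $0$. Estimate $V_t$ from the equation, using $\kappa_k\le Ck^2$. With weight $-\gamma$ we get
\[
|V|_*\le C(\e^2+J^{-1})|V|_*+C\sum_{0<|k|\le Jk_1}k^2|V_k(0)| .
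\]
Choose $J\ge4C$, so that the first term on the right is absorbed. By Proposition \ref{prop-bulk}, it follows that $\vp_t$, $\vp_y$ and $U$ at time $0$ are Lipschitz functions of the $J$ coefficients. The set $\mathscr B$ is invariant under time shifts, so the same functions serve at all times. This gives the differential equation, whose right-hand side extends to a Lipschitz field on $\R^J$.

For the last assertion, note that Section \ref{sec-equiv} and the appendix remain valid if $3/2$ is replaced by $5/4$ in \eqref{norm}. Let $\vp$ solve \eqref{problem} on $\R$, and normalize $\vp^m=\vp(\cdot+t_m)$ to have zero mean at $t=0$. By the Arzel\`a--Ascoli theorem, a subsequence converges in the weaker seminorm $|\cdot|_*$, with weight $-\gamma_0$, on every half-line. The limit satisfies $|\vp^\infty|_*\le C\e^4$ in the original seminorm.

The translates of $U^F$ and $F_0$ tend to zero with this weight. The estimate in the proof of Proposition \ref{prop-bulk} then shows that the translates of $U$ tend to $U[\vp^\infty]$, computed with $F=0$. Hence $\mathcal E[\vp^\infty]=0$, and the limit belongs to $\mathscr B$.\qed

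\appendix
\section{Linear estimates}
\subsection{Multipliers}
Let $\mu=(1+|\lambda|+k^2)^{1/2}$ and
\[
\Sigma_k=\{\lambda:|\arg(\lambda+c\kk^2)|<\pi/2+c\},
\]
where $c>0$ is small and depends only on $P$. A \emph{symbol of order $l$} is a scalar or operator-valued function, holomorphic in $\lambda\in\Sigma_k$ and bounded by a constant times $\mu^l$. Since $\operatorname{Re}X\asymp|X|\asymp|\nu|\asymp\mu$ on $\Sigma_k$, the functions $X^l$ and $\nu^l$ are symbols of order $l$.

We use the following case of \cite[Theorem 6.2]{amann}. Let $\mathbf m(\varsigma)$, $\varsigma\in\R$, take values in the bounded operators between two arbitrary Banach spaces, and suppose that $\|\mathbf m^{(i)}(\varsigma)\|\le C_i\langle\varsigma\rangle^{\beta'-i}$ for all $i$. Then $\mathbf m$ is a bounded Fourier multiplier from $C^{\beta+\beta'}(\R)$ to $C^\beta(\R)$ when both exponents are positive nonintegers. Its norm is controlled by the $C_i$.

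\begin{lemma}\label{lem-mult}
With any weight $|\gamma|\le c/2$, a symbol of order $l$ maps level $j+l$ boundedly into level $j$, and its output depends only on the past of its input. In particular, $L$ has a bounded inverse from level $0$, with values in $Y_e$, into $\mathscr T$. This holds on the whole line, and on $z<0$ with a Dirichlet condition. If $Lh=f$ on the line and $f=0$ for $z>0$, then
\begin{equation}\label{trace}
h(0)=X^{-1}\int_{-\infty}^0e^{(\nu-1)z}f\,dz .
\end{equation}
\end{lemma}

\begin{proof}
For each $k$, rescale time by $\kk^2$. The $k$th term of \eqref{norm} becomes $\kk^{j+3/2}$ times a standard H\"older norm. Cauchy's inequalities give the hypotheses of the multiplier theorem on the line $\operatorname{Re}\lambda=\gamma$, uniformly in $k$. Causality follows from the Paley--Wiener theorem. Half-lines are treated by extension and restriction.

Conjugation by $e^{z/2}$ turns $L$ into $X^2/4-\partial_z^2$. Its inverse has kernel $X^{-1}e^{-X|z-z'|/2}$, minus the reflected kernel in the Dirichlet case. Thus $\partial_z^iL^{-1}$ is a symbol of order $i-2$ for $i=0,1,2$, and \eqref{trace} follows.
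\end{proof}

\subsection{The symbol $d$}
\begin{lemma}\label{lem-d}
We have $d=(\lambda+\kappa_k)d_1$, where $d_1^{\pm1}$ are symbols of order $\pm1$. For some $k_0>0$, $\kappa_k=4k^4+O(k^6)\ge2k^4$ if $|k|\le k_0$, and $\kappa_k=k^2$ otherwise. For $f$ vanishing when $t\le-1$, the following estimates hold.
\begin{enumerate}[\rm(a)]
\item If $\zeta=d^{-1}sf$ or $\zeta=d^{-1}k^2f$, then $\e^2\|\zeta\|_2+|\zeta|_*\le C\|f\|_1$ with any weight $0\le\gamma\le\gamma_0$.
\item $|d^{-1}f|_*\le C\gamma^{-1/2}\|f\|_{-1}$ with any weight $0<\gamma\le\gamma_0$.
\item $\|d^{-1}f\|_2\le C\gamma^{-1}\|e^{\gamma t}f\|_{-1}$ for $0<\gamma\le c/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\operatorname{Re}\lambda\ge0$. If $\operatorname{Im}\lambda>0$, then $0<\arg\nu<\arg s\le\pi/2$. So $s^2/\nu$ has positive imaginary part, and $\operatorname{Im}d>0$. The case $\operatorname{Im}\lambda<0$ is symmetric. For real $\lambda\ge0$ we have $d>0$ unless $\lambda=0$ and $k=0$. Hence the origin is the only zero with $\operatorname{Re}\lambda\ge0$.

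Near the origin, $d=\lambda+4s^2+O(s^3)$ is holomorphic in $(\lambda,k^2)$. The implicit function theorem gives the root $-\kappa_k$ and the factorization, with $|d_1|\asymp1$. For large $\mu$ we have $|d|\asymp\mu^3$ on $\Sigma_k$. On the remaining compact set, $d$ and $\lambda+\kappa_k$ do not vanish if $c$ is small. This proves the first claim.

It remains to estimate $R=(\lambda+\kappa_k)^{-1}$, which is convolution with $e^{-\kappa_kt}\mathbf 1_{t>0}$. On any level and with weight $\gamma\ge0$, we have $\|\lambda R\|\le2$ and $\|R\|\le(\kappa_k+\gamma)^{-1}$. Since $\kappa_k\asymp k^4/\kk^2$,
\[
\|k^2R\|\le C\min(\e^{-2},\gamma^{-1/2}),\qquad\|k^4R\|\le C\kk^2 .
\]
Applying these bounds to $d_1^{-1}f$ gives (a) and (b). In (c) they control the time derivative and the modes $|k|\ge1$. For $|k|\le1$ use in addition $\sup|Rg|\le\int|g|\,dt$, with $g=d_1^{-1}f_k$.
\end{proof}

\subsection{The Oseen system}
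Let $\mathbb Q=\nabla\Delta^{-1}\dv$ and $\mathbb P=1-\mathbb Q$. On a mode $k\ne0$, the operator $\mathbb Q$ is $e_1\otimes e_1$ plus a convolution in $z$ whose kernel has entries bounded by $|k|e^{-|k||z|}$. By symmetry, the zero mode of a vector field is parallel to $e_1$, and there we set $\mathbb Q=1$. Hence $\mathbb P$ and $\mathbb Q$ are bounded on $Y$, uniformly in $k$, and commute with $\partial_z$.

\begin{lemma}\label{lem-oseen}
The system $L_Pw+\nabla\Pi=f$, $\dv w=\dv w^\sharp$ has a unique solution $(w,\nabla\Pi)\in\mathscr V\times\mathscr F$. With any weight $|\gamma|\le\gamma_0$,
\[
\|w\|_{\mathscr V}+\|\nabla\Pi\|_{\mathscr F}\le C\|w^\sharp\|_{\mathscr V}+C\e^{-2}\|f\|_{\mathscr F}.
\]
The term $\e^{-2}\|f\|_{\mathscr F}$ can be replaced by $\|f\|_{\mathscr F_c}$. If $f$ is supported in $-1\le t\le0$, it can be replaced by $\|f\|_{\mathscr F}$.
\end{lemma}

\begin{proof}
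Applying $\mathbb P$ and $\mathbb Q$ shows that the only possible solution is
\[
w=\mathbb Qw^\sharp+\mathcal O\mathbb Pf,\qquad\nabla\Pi=\mathbb Q(f-L_Pw^\sharp).
\]
Here $\mathcal O=L_P^{-1}$ acts on the modes $k\ne0$ by convolution in $(t,z)$ with
\[
e^{-Pk^2t}\mathcal G(t,z),\qquad\mathcal G(t,z)=(4\pi Pt)^{-1/2}e^{-(z-t)^2/(4Pt)},\quad t>0 .
\]
A weight replaces $Pk^2$ by $Pk^2+\gamma\ge Pk^2/2$. So $\mathcal O$ has norm at most $C\e^{-2}$ on every level. Its norm is at most $C$ on functions supported in $-2\le t\le1$, since the time integral then runs over a bounded interval.

Next, $\int_0^\infty\mathcal G\,dt=\min(1,e^{z/P})\le1$, this being the Green function of $\partial_z-P\partial_z^2$. The kernel is positive and the convolution commutes with differences in time. Hence, mode by mode,
\begin{equation}\label{green}
\|\mathcal Og\|_j\le\int_\R\|g(\cdot,z)\|_j\,dz,
\end{equation}
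and likewise when $g$ is a function of $t$ times a finite measure in $z$. If $g=\mathbb Pg'$ and $g'$ has values in $Y_c$, the integral is at most $C\|g'\|_j$, because the kernels of $\mathbb P$ are bounded in $L^1$.

To gain regularity, let $\mathcal O_1=(1+L_P)^{-1}$. The operator $P\partial_z^2-\partial_z$ generates an analytic semigroup of contractions in the sup-norm. So $\partial_z^i\mathcal O_1$ is a symbol of order $i-2$ for $i=0,1,2$, if $c$ is small. By Lemma \ref{lem-mult}, $\mathcal O_1$ maps $\mathscr F$ boundedly into $\mathscr V$. For $f=f^0+\partial_zf^1$ we have
\[
\mathcal O\mathbb Pf=\mathcal O_1\big((1+\mathcal O)\mathbb Pf^0+\partial_z(1+\mathcal O)\mathbb Pf^1\big),
\]
which gives the three estimates for $w$. For the last one, first multiply $f^0$ and $f^1$ by a cut-off in time. The estimate for $\nabla\Pi$ holds because $L_P$ maps $\mathscr V$ boundedly into $\mathscr F$.
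\end{proof}

\begin{lemma}\label{lem-div}
Let $\mathcal I$ be convolution in $z$ with $\frac12(\operatorname{sgn}z,-ik/|k|)e^{-|k||z|}$ for $k\ne0$, and with $\mathbf 1_{z>0}\,e_1$ for $k=0$. Then $\dv\mathcal I\beta=\beta$. If $\beta=\one\dv\Gamma$, then
\[
\|\mathcal I\beta\|_0\le C\|\beta\|_0,\qquad\|\mathcal I\beta\|_{\mathscr V}\le C(\|\beta\|_0+\|\one\Gamma\|_1),
\]
with any weight, the norms on the right being taken with values in $Y_c$.
\end{lemma}

\begin{proof}
For $k\neq0$ we have $\mathcal I=\nabla\Delta^{-1}$, and for $k=0$ it is a primitive. The kernels are bounded by $1$, which gives the first estimate. The second follows from the identities
\[
\partial_z\mathcal I\beta=\mathbb Q(\beta e_1),\qquad\mathcal I\beta=\mathbb Q(\one\Gamma)+\mathcal I\big(\Gamma_1(0^-)\delta_0\big).\qedhere
\]
\end{proof}

\end{document}
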